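\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Ad}{{\mathbf A}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dep}{dp}

\begin{document}

\title{Counting wild extensions\\ with simple Galois group by discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the extensions of a global function field of characteristic $p$ whose Galois group is a universal Chevalley group over $\F_p$ of rank at least two with trivial center, such as $SL_n(\F_p)$ with $n$ prime to $p-1$, or $E_8(\F_p)$. When $p$ and the constant field are large, we prove the asymptotic formula predicted by the Malle--Bhargava principle, with a power saving. It holds for the discriminant in every transitive permutation representation, and for every Artin conductor.

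The exponent is explicit and comes from wild ramification. The main tool is an effective equidistribution theorem for translates of the graph of Frobenius in an adelic quotient.
\end{abstract}

Let $K$ be a global function field of characteristic $p$ with constant field $\F_q$, let $G$ be a finite group and let $V$ be a complex representation of $G$. For a continuous homomorphism $\rho\colon G_K\to G$ and a place $v$, let $f(\rho_v)$ be the Artin exponent of $V\circ\rho$ at $v$. Let ${\cal N}(n)$ be the number of surjective $\rho$ with $\sum_vf(\rho_v)\deg v=n$. For a permutation representation $V$, this sum is the degree of the discriminant, and the growth of ${\cal N}(n)$ is the subject of Malle's conjecture \cite{Ma}. Bhargava's heuristic \cite{Bh2} compares ${\cal N}(n)/|G|$ with the coefficient $Z_n$ of
\begin{equation}
Z(s)=\prod_v\frac1{|G|}\sum_{\rho_v\colon G_{K_v}\to G}q^{-sf(\rho_v)\deg v}=\sum_nZ_nq^{-ns}.
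\label{eqZ}
\end{equation}

For $p\nmid|G|$, $K=\F_q(t)$ and $q$ large, the order of growth was found by Landesman--Levy \cite{LL}, after the upper bounds of \cite{ETW}; see \cite{San} for the leading constant. For $p$ dividing $|G|$, a conjecture was formulated by Darda--Yasuda \cite{DY}. Apart from extensions of degree at most $5$ \cite{BSW}, the known global results concern abelian groups \cite{La}, \cite{Po}, \cite{Gu}, and $p$-groups of class two ordered by the last ramification jump \cite{GS}. No asymptotic formula seems to have been published for a non-abelian simple group of order divisible by $p$.

We take $G=H(\F_p)$, where $H$ is split, simply connected, almost simple and of rank at least $2$, and we assume that $G$ has trivial center. For $p$ large in terms of the root system and $q$ large in terms of $G$ and $V$, we prove in Theorem \ref{thmmain} that
$${\cal N}(n)=|G|\,Z_n+O(q^{(a-\delta)n})=c(n)\,q^{an}+O(q^{(a-\delta)n})$$
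whenever $G$ acts non-trivially on $V$. Here $\delta>0$, the function $c(n)$ is periodic and non-zero, and $a$ is given by (\ref{eqa}). Corollary \ref{cormain} is the resulting count of fields by discriminant. Example \ref{exSL} shows that $a$ can be almost twice the value given by Malle's formula. The size of $q$ is used in a single estimate at the end of the proof. We do not know how to remove this hypothesis.

We parametrize extensions by Lang torsors, cf.\ \cite[\S2.2]{GS}. The dominant local extensions have a whole Sylow $p$-subgroup of $G$ as wild inertia group. We compute their ramification filtration in Proposition \ref{prgen}, using Saito's description \cite{Sa} of the filtration of Abbes--Saito \cite{AS} by a dilatation of the self product. Proposition \ref{prerr} shows that all other local extensions are of lower order.

The test function detecting the dominant extensions is supported on a very small part of a double coset, so bounds for Hecke operators do not suffice to count them. We use instead Theorem \ref{thmeq}, on the graph of the Frobenius endomorphism. Its proof follows the strategy of Einsiedler--Margulis--Venkatesh \cite{EMV} and of \cite{EMMV}, which was brought to positive characteristic by Mohammadi--Tamam \cite{MT}. Here the embedding of the acting group is inseparable, and the argument has to be run twice. The treatment of the cusps adapts the non-divergence method of Margulis and Kleinbock--Tomanov \cite{KT}. Discarding reducible objects in the cusps and sieving them out elsewhere is modeled on \cite{Bh1}.

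\tableofcontents

\section{Local classes}

Throughout the article, $H$ is as above, $B=TU$ is a Borel subgroup with split maximal torus $T$, and $W$ is the Weyl group. Let $N\geqq3$ be the number of positive roots, $h$ the Coxeter number and $\theta$ the highest root. Let $u_\alpha\colon{\mathbf G}_a\to U_\alpha$ be the root subgroups, and let $U_m$ be generated by the $U_\alpha$ with $\hgt\alpha\geqq m$. We fix an embedding $H\subset SL_M$ over $\F_p$.

We assume that $G=H(\F_p)$ has trivial center and that $p>2h$ is sufficiently large in terms of the root system. Then $G$ is simple and the center of $H$ has odd order. Hence $H$ is of type $A_{2m},E_6,E_8,F_4$ or $G_2$, and the half sum $\lambda$ of the positive coroots is a cocharacter of $T$. It satisfies $\langle\lambda,\alpha\rangle=\hgt\alpha$.

Trivial summands of $V$ do not affect conductors, so we assume $V^G=0$ and $d=\dim V>0$. We put
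\begin{equation}
f_0=\codim V^{U(\F_p)\lambda(\F_p^\times)}+\frac1{p-1}\sum_{m=1}^{h-1}\codim V^{U_m(\F_p)},
\qquad a=\frac{N+1}{f_0}.
\label{eqa}
\end{equation}

The letters $A,C,\delta$ denote positive constants {\em depending only on $H,p$ and $V$}, which may change from line to line. The constants implied by $\ll$ and $O$ may also depend on $K$.

\subsection{Lang torsors and orbital integrals}

Let $\sigma$ be the Frobenius endomorphism of $H$. For a field $k\supset\F_p$ and $b\in H(k)$, choose $x\in H(k^{\rm sep})$ with $x^{-1}\sigma(x)=b$ and set $\rho_b(\tau)=x\tau(x)^{-1}$. This is a homomorphism $G_k\to G$. If $b$ lies in a smooth connected subgroup $H'$ defined over $\F_p$, we may take $x\in H'$, and then $\rho_b$ has values in $H'(\F_p)$.

If $k$ is local or global, then $H^1(k,H)$ is trivial \cite{BT}, \cite{H2}. So $b\mapsto\rho_b$ identifies the orbits of $\sigma$-conjugation $b\mapsto g^{-1}b\sigma(g)$ with the conjugacy classes of homomorphisms, and stabilizers with centralizers. We call both {\em classes}.

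Let $F=\kappa((\pi))$ with $\#\kappa=Q$, with valuation ring ${\cal O}$ and valuation ${\rm ord}$, extended to $F^{\rm sep}$. For a ramified class $\xi=[\rho]$, let $r(\xi)\geqq0$ be the last jump in the classical upper numbering. We have
$$f(\xi)=\int_{-1}^\infty\codim V^{\rho(G_F^r)}\,dr,\qquad 1+r(\xi)\leqq f(\xi)\leqq d(1+r(\xi)).$$
The valuation of the different of the splitting field lies between $(1+r(\xi))/2$ and $1+r(\xi)$. The {\em mass} of a class is the inverse of the order of its centralizer. We extend it additively to sets of classes and linearly to functions.

Let $\K_0=H({\cal O})$ have volume $1$, and let $\K_j$ be the kernel of reduction modulo $\pi^j$. For a locally constant function $\varphi$ of compact support on $H(F)$, the orbital integral $O_\varphi(b)=\int\varphi(g^{-1}b\sigma(g))\,dg$ is a function on classes. For a compact open set $S$, we write $O_S$ for the orbital integral of its characteristic function.

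\begin{lm}\label{lmorb}
{\rm 1.} We have $\mass(O_\varphi)=\int\varphi$.

{\rm 2.} $O_{\K_0}$ is the characteristic function $1_{\rm ur}$ of the unramified classes.

{\rm 3.} The group $J=\{g\in H(F)\mid\pi^{-\lambda}\sigma(g)\pi^\lambda\in\K_0\}$ is an Iwahori subgroup of $\K_0$. The function $O_\lambda=O_{\K_0\pi^{-\lambda}\sigma(\K_0)}$ has integral values and equals $\#(H/B)(\kappa)\cdot O_{\K_0\pi^{-\lambda}}$.
\end{lm}

\begin{proof}
1. Since $d\sigma=0$, the map $g\mapsto g^{-1}b\sigma(g)$ is \'etale and locally preserves Haar measure. Its fibers are the cosets of the stabilizer of $b$. So the classes are open, and the integral of $\varphi$ over a class $\xi$ is $\mass(\xi)O_\varphi(\xi)$.

2. The Lang map is finite \'etale, so for $b\in\K_0$ the point $x$ is integral and unramified. If $g^{-1}b\sigma(g)\in\K_0$ too, then $xg$ is integral and $g\in\K_0$. By Lang's theorem, every unramified class meets $H(\kappa)$.

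3. We have $u_\alpha(y)\in J$ if and only if $p\,{\rm ord}(y)\geqq\hgt\alpha$. As $0<|\hgt\alpha|<p$, the group $J$ contains the Iwahori subgroup attached to the opposite of $B$, and no further affine root subgroup. So they are equal, by the description of the subgroups containing an Iwahori subgroup \cite{IM}. Hence $\K_0\pi^{-\lambda}\sigma(\K_0)$ is a disjoint union of $[\K_0:J]$ sets $\sigma$-conjugate to $\K_0\pi^{-\lambda}$. It is stable under $\sigma$-conjugation by $\K_0$, so $O_\lambda(b)$ counts cosets $g\K_0$.
\end{proof}

We call $|g|=-\min_{i,j}{\rm ord}(g_{ij})\geqq0$ the {\em size} of $g\in H(F^{\rm sep})$. We have $|gg'|\leqq|g|+|g'|$ and $|g|+|g^{-1}|\leqq M|g|$.

\begin{lm}\label{lmsize}
{\rm 1.} If $j>M|b|$, then $\K_jb$ is contained in the class of $b$.

{\rm 2.} Every class $\xi$ contains an element $b$ with $|b|\leqq A(1+f(\xi))$.

{\rm 3.} We have $f(\rho_b)\leqq A|b|$ for every $b\in H(F)$.
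\end{lm}

\begin{proof}
1. For $k\in\K_j$, the map $g\mapsto b\sigma(g)b^{-1}k^{-1}$ is a contraction of $\K_j$. Its fixed point satisfies $g^{-1}b\sigma(g)=kb$.

2. Take any $b$ in $\xi$, and let $L$ be the splitting field, so that $x\in H(L)$. We may multiply $x^{-1}$ on the left by $H(F)$, and it suffices to make its size at most $A(1+f(\xi))$. Write $x^{-1}=utk$ with $u\in U(L)$, $t\in T(L)$ and $k\in H({\cal O}_L)$. After multiplying by $T(F)$, we have $|t|\leqq A$. Then the cocycle
$$c_\tau=u^{-1}\tau(u)=tk\,\rho_b(\tau)\,\tau(k)^{-1}\tau(t)^{-1}$$
has size at most $A$.

Take $y$ of trace $1$ in the inverse different, so that ${\rm ord}(y)\geqq-f(\xi)$. Filter $U$ by a central series whose quotients are root subgroups. Suppose that $c$ has values in a given step, with coordinate $c_{\tau,\alpha}$ in its top quotient. Replacing $u$ by $u\cdot u_\alpha(\sum_\tau c_{\tau,\alpha}\tau(y))$ moves $c$ into the next step. After $N$ such changes, we get $u_1\in U(L)$ of size at most $A(1+f(\xi))$ with $uu_1\in U(F)$. Replace $x^{-1}$ by $(uu_1)^{-1}x^{-1}=u_1^{-1}tk$.

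3. The equation $\sigma(x)=xb$ gives $|x|\leqq|b|$. For $\tau\neq1$ in ${\rm Gal}(L/F)$, the matrix $(\tau(x)-x)x^{-1}=\rho_b(\tau)^{-1}-1$ has a unit entry. So some entry $y\in{\cal O}_L$ of $\pi^{|b|}x$ satisfies ${\rm ord}(\tau y-y)\leqq M|b|$. Thus the different has valuation at most $|G|M|b|$.
\end{proof}

\subsection{Ramification of generic classes}

Let $z^{p-1}=\pi$ and $F_1=\bar\kappa((z))$. Let $\omega(\tau)=\tau(z)/z\in\F_p^\times$ for $\tau$ in the inertia group. For $u\in U(\kappa)$ and $t\in T(\kappa)$, consider
$$b=ut\pi^{-\lambda}\in B(F)\cap\K_0\pi^{-\lambda}.$$
Then $\rho_b$ has values in $B(\F_p)$, and its projection to $T(\F_p)$ is $\lambda\circ\omega$ on inertia. Take $t_1\in T(\bar\kappa)$ with $t_1^{p-1}t=1$ and put $u'=t_1^{-1}ut_1$. Over $F_1$, the $\sigma$-conjugate of $b$ by $t_1z^\lambda$ is $b'(z)=z^{-\lambda}u'z^\lambda$.

\begin{lm}\label{lmbreak}
For every integer $m\geqq1$, we have $\rho_b(G_{F_1}^{m+})\subset U_{m+1}(\F_p)$.
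\end{lm}

\begin{proof}
We use the following criterion. Let $Y\to{\mathbf G}_{m,\bar\kappa}$ be a torsor under a finite group $\Gamma$. Embed ${\mathbf G}_m^2$ in the dilatation
$$P={\rm Spec}\ \bar\kappa[z,\zeta,(1+z^m\zeta)^{-1}]$$
by $z_1=z$ and $z_2=z(1+z^m\zeta)$. Suppose that the normalization of $P$ in $(Y\times Y)/\Gamma$ is \'etale over $P$ along the section over $\zeta=0$ defined by the diagonal of $Y$. Then $G_{F_1}^{m+}$ acts trivially on $Y$. This is \cite[Definition 2.12, Proposition 2.27]{Sa} for the multiplicity $m+1$. The numbering there is the classical one shifted by $1$ \cite[Proposition 3.7]{AS}.

Work in $U/U_{m+1}$, and let $Y$ be defined by $x^{-1}\sigma(x)=b'(z)$. Put $y=z^\lambda x_1^{-1}x_2z^{-\lambda}$ and $e=1+z^m\zeta$. Then $(Y\times Y)/\Gamma$ is defined by
$$y=u'\cdot\pi^{-\lambda}\sigma(y)\pi^\lambda\cdot e^{-\lambda}u'^{-1}e^\lambda,$$
and the diagonal is $y=1$. Write the coordinates of $y$ as $z^m\eta_\alpha$. Those of $\pi^{-\lambda}\sigma(y)\pi^\lambda$ are $z^{pm-(p-1)\hgt\alpha}\eta_\alpha^p$. They are divisible by $z^m$ since $\hgt\alpha\leqq m$. So the right side is $1$ modulo $z^m$, and the equations express each $\eta_\alpha$ as a polynomial in the $\eta_\beta^p$ with coefficients regular on $P$.

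These equations define a scheme \'etale over $P$, which contains the section $\eta=0$ over $\zeta=0$. By Zariski's main theorem it is open in the normalization. So the criterion applies.
\end{proof}

\begin{df}
We call $(u,t)$ {\rm generic} if, for each $m\geqq1$, the image of $G_{F_1}^m$ in $(U/U_{m+1})(\F_p)$ is $(U_m/U_{m+1})(\F_p)$. Let ${\cal S}$ be the set of classes of the elements $ut\pi^{-\lambda}$ with $(u,t)$ generic.
\end{df}

\begin{pr}\label{prgen}
{\rm 1.} For $(u,t)$ generic and $m-1<(p-1)r\leqq m$ with $m\geqq1$, we have $\rho_b(G_F^r)=U_m(\F_p)$. In particular $f=f_0$ on ${\cal S}$.

{\rm 2.} We have $\mass({\cal S})\geqq Q^N-CQ^{N-1}$.
\end{pr}

\begin{proof}
1. We have $G_F^r=G_{F_1}^{(p-1)r}$ for $r>0$. The image lies in $U_m(\F_p)$ by Lemma \ref{lmbreak}. For each $m'\geqq m$, it contains a subgroup of $U_{m'}(\F_p)$ mapping onto $(U_{m'}/U_{m'+1})(\F_p)$. So it is all of $U_m(\F_p)$.

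2. Let $l$ be a non-zero linear form on $(U_m/U_{m+1})(\F_p)$, and let $\alpha$ be a root of height $m$ on which it does not vanish. Multiplying $u$ by $u_\alpha(c)$ changes $\rho_b|G_{F_1}$ modulo $U_{m+1}$ by the Artin--Schreier character of $\alpha(t_1)^{-1}cz^{-m}$. For $c\ne0$, this character is non-trivial on $G_{F_1}^m$, because $m<p$. So $l\circ\rho_b$ vanishes on $G_{F_1}^m$ for at most one $c\in\kappa$. Hence the proportion of non-generic pairs is at most $C/Q$.

The group $T(\kappa)$ acts on generic pairs by $\sigma$-conjugation. It remains to show that any $g\in H(F)$ carrying a generic $ut\pi^{-\lambda}$ to a generic $u_2t_2\pi^{-\lambda}$ lies in $T(\kappa)$. Indeed, $\mass({\cal S})$ is then the number of generic pairs divided by $\#T(\kappa)$.

Let $x,x_2\in B(F^{\rm sep})$ solve the two Lang equations. Then $xgx_2^{-1}\in G$ normalizes the common wild inertia image $U(\F_p)$, so $g\in B(F)$. The $(p-1)$-th power of the $T$-component of $g$ lies in $T(\kappa)$, so this component lies in $T(\kappa)$. Thus we may assume $g\in U(F)$ and $t_2=t$.

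If $g\neq1$, let $y\ne0$ be a coordinate of $g$ at a root $\alpha$ of minimal height $m$. Then $\alpha(t)\pi^{-m}y^p-y\in\kappa$. Since $0<m<p-1$, this element has negative valuation if ${\rm ord}(y)\leqq0$, and has valuation ${\rm ord}(y)$ if ${\rm ord}(y)>0$. Both are impossible.
\end{proof}

Taking $Q$ large, we see that $f_0$ is an integer.

\subsection{Masses of the other classes}

\begin{lm}\label{lmmass}
{\rm 1.} For every integer $m\geqq0$, the ramified classes with $r(\xi)\leqq m$ have mass at most $CQ^{Nm}$.

{\rm 2.} Outside a set of mass at most $CQ^{N-1}$, every wild class $\xi\notin{\cal S}$ with $r(\xi)\leqq1$ has wild inertia image conjugate to $U(\F_p)$ and satisfies $r(\xi)\geqq h/(p-1)$.
\end{lm}

\begin{proof}
Let $F^t$ be the maximal tame extension, and let $\Lambda$ be a finite $\F_p[{\rm Gal}(F^t/F)]$-module. Artin--Schreier theory gives ${\rm Hom}(G_{F^t},\F_p)=\bigoplus_s\bar\kappa\pi^{-s}$. Here $s$ runs through the positive rational numbers that are $p$-adic units, and the summand of index $s$ has jump $s$. Let $n_s$ be the multiplicity in $\Lambda\otimes\bar\kappa$ of the inertial character $\tau\mapsto\tau(\pi^s)/\pi^s$. By Hilbert 90, the Galois invariants of $\Lambda\otimes\bar\kappa\pi^{-s}$ have order $Q^{n_s}$. Restricting cocycles to $G_{F^t}$, we obtain
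\begin{equation}
\#Z^1(G_F/G_F^{r+},\Lambda)\leqq\#Z^1({\rm Gal}(F^t/F),\Lambda)\cdot Q^{\sum_{s\leqq r}n_s}.
\label{eqcoc}
\end{equation}
The first factor is at most $(\#\Lambda)^2$. It equals $p$ if $\Lambda$ is a ramified character. Each inertial character occurs for at most one $s$ in each interval $(i,i+1]$.

1. Fix the image $\Gamma$ of $\rho$, the image $\Gamma_1$ of wild inertia, and the tame homomorphism $G_F\to\Gamma/\Gamma_1$. There are at most $C$ choices. Lift successively along the lower $p$-central series of $\Gamma_1$. At each step, the set of lifts is empty or a torsor under a group of cocycles as in (\ref{eqcoc}). So there are at most $CQ^{m\log_p|\Gamma_1|}$ homomorphisms, and $|\Gamma_1|\leqq p^N$.

2. By this count we may assume $\Gamma_1=U(\F_p)$. Then $\rho$ has values in $B(\F_p)$, and its projection to $T(\F_p)$ is $\mu\circ\omega$ on inertia for some cocharacter $\mu$. For $\alpha>0$, let $j_\alpha\in[1,p-1]$ be congruent to $\langle\mu,\alpha\rangle$ modulo $p-1$. Lift along a central series of $U$ with root subgroups as quotients. For $r\leqq1$, the root $\alpha$ contributes to (\ref{eqcoc}) at most one factor $Q$, and only if $j_\alpha/(p-1)\leqq r$. This proves the assertion when some $j_\alpha$ is at least $h$.

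Suppose that all $j_\alpha<h$. Since $p>2h$, the function $\alpha\mapsto j_\alpha$ is then additive. As $\hgt\theta=h-1$, we get $j_\alpha=\hgt\alpha$. Since $G$ has trivial center, it follows that $\mu\circ\omega=\lambda\circ\omega$. By (\ref{eqcoc}) there are at most $\#T(\F_p)(pQ)^N=\#B(\F_p)Q^N$ such homomorphisms to $B(\F_p)$. So their classes have mass at most $Q^N$. They include ${\cal S}$, and we conclude by Proposition \ref{prgen}.2.
\end{proof}

An {\em error term} is a triple $e=(\xi_e,f_e,c_e)$ of one of the following kinds:
\begin{itemize}
\item[(1)] $(\xi,f(\xi),1)$, for a ramified class $\xi\notin{\cal S}$;
\item[(2)] $(\xi,f_0,1_{\cal S}(\xi)-O_\lambda(\xi))$, for a class $\xi$ in the support of $O_\lambda$.
\end{itemize}
By Lemma \ref{lmsize}.3, $f$ is at most $A$ on the support of $O_\lambda$. So $f(\xi_e)\leqq Af_e$ in both cases. As functions on classes, we have
\begin{equation}
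Q^{-sf}=1_{\rm ur}+Q^{-sf_0}O_\lambda+\sum_ec_eQ^{-sf_e}1_{\xi_e}.
\label{eqdec}
\end{equation}

\begin{pr}\label{prerr}
There exists $a'<a$, depending only on $H,p$ and $V$, such that
$$\sum_e|c_e|\mass(\xi_e)\,Q^{-a'f_e}\leqq CQ^{-1-\delta}.$$
\end{pr}

\begin{proof}
Let $\varepsilon$ denote quantities depending only on $p$ and the root system, and tending to $0$ as $p\to\infty$. By Gluck's theorem \cite{Gl}, we have $|\chi(g)|\leqq c\,p^{-1/2}\chi(1)$ for $g\neq1$ and every non-trivial irreducible character $\chi$ of $G$, with an absolute constant $c$. So $\dim V^\Gamma\leqq(|\Gamma|^{-1}+\varepsilon)d$ for every subgroup $\Gamma$. Hence $f\geqq(\frac12-\varepsilon)d$ on tame ramified classes, and $f\geqq(1-\varepsilon)(1+r)d$ on wild classes. Also
$$(1-\varepsilon)d\leqq f_0\leqq\Bigl(1+\frac{h-1}{p-1}\Bigr)d.$$
For $p$ large we can therefore choose $a'<a$ with $a'd>N+\frac34$ and $a'(f_0+1)>N+1$. We may also assume $(1-\varepsilon)(N+\frac34)\geqq N+\frac23$.

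By Lemma \ref{lmmass}.1, the tame classes contribute at most $CQ^{-3/2}$. The classes with $m-1<r\leqq m$ contribute at most $CQ^{-2m/3}$, and the sum over $m\geqq2$ is at most $CQ^{-4/3}$. Since $O_\lambda\geqq1_{\cal S}$, the terms of kind (2) satisfy
$$\sum|c_e|\mass(\xi_e)=\#(H/B)(\kappa)-\mass({\cal S})\leqq CQ^{N-1}.$$
So these terms and the exceptional set of Lemma \ref{lmmass}.2 contribute at most $CQ^{-5/3}$.

The remaining classes have mass at most $CQ^N$, and it suffices to show that $f>f_0$ for them. Let $V_1$ be a non-trivial irreducible representation of $G$. The Bruhat decomposition and Mackey's formula give $\dim V_1^{U(\F_p)}\leqq|W|$. The long roots contain a system of type $A_2$. So $G$ has a subgroup $\F_p^2$ whose non-trivial characters are all conjugate, and $\dim V_1\geqq p^2-1$. Thus Lemma \ref{lmmass}.2 gives, for $p$ large,
$$\frac fd\geqq1-\frac{|W|}{p^2-1}+(1-\varepsilon)\frac h{p-1}>1+\frac{h-1}{p-1}\geqq\frac{f_0}d.$$
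\end{proof}

\section{Equidistribution}

Let $\Ad$ be the ad\`ele ring of $K$, and let $X=H(K)\backslash H(\Ad)$, with its invariant probability measure $\mu_X$. For an effective divisor $\n$, let $\K(\n)$ be the principal congruence subgroup of $\K(0)=\prod_vH({\cal O}_v)$. Its orbits on $X$ are called {\em cells of level $\n$}. We fix a place $w$. The notation $F,\pi,Q,\K_j$ now refers to $F=K_w$, and we regard $H(F)$ as a subgroup of $H(\Ad)$. In this section $q$ is arbitrary.

\subsection{The cusps}

By reduction theory \cite{H1}, each cell $E$ of level $0$ has a representative $x_E=ut\in B(\Ad)$ with $|\alpha(t)|_\Ad\gg1$ for all simple roots $\alpha$. We fix one, and let $\dep(E)$ be the maximum of $\log_q|\alpha(t)|_\Ad$ over the simple roots. For $R\geqq1$, let $X_R$ be the union of the $E$ with $\dep(E)\leqq R$.

By Riemann--Roch and the finiteness of the class number, the number of such $E$ is at most polynomial in $R$. The stabilizer $H(K)\cap x_E\K(0)x_E^{-1}$ consists of endomorphisms of a vector bundle filtered by line bundles of degrees at most $AR+O(1)$ in absolute value. So it has order $\ll q^{AR}$. Hence
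\begin{equation}
\mu_X(c)\gg q^{-A(R+\deg\n)}\quad\text{for every cell $c\subset X_R$ of level $\n$.}
\label{eqcell}
\end{equation}
In particular there are $\ll q^{A(R+\deg\n)}$ such cells.

Fix $E$ with $\dep(E)$ large, and a simple root $\alpha$ attaining the maximum. Let $P\supset B$ be the corresponding maximal parabolic subgroup, with unipotent radical $U_P$. Let $e_\alpha$ be a highest weight vector of the irreducible $H$-module with fundamental highest weight $\varpi_\alpha$. The line through $e_\alpha$ has stabilizer $P(K)$ in $H(K)$, and it is the space of $U_P$-invariants. Define the adelic norm $\|\ \|$ by an $\F_p$-basis of weight vectors, and set ${\sf h}(y)=\|y^{-1}e_\alpha\|$. This function is left invariant under $P(K)$ and $U(\Ad)$, and right invariant under $\K(0)$.

If $\gamma\in H(K)$ is not in $P(K)$, take a minimal weight $\mu$ occurring in $\gamma^{-1}e_\alpha$. The product formula gives ${\sf h}(\gamma x_E)\geqq|\mu(t)|_\Ad^{-1}$. Since $\varpi_\alpha-\mu-\alpha$ is a sum of simple roots, we get
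$${\sf h}(\gamma x_E)\geqq{\sf h}_E:=c_K\,q^{\dep(E)}{\sf h}(x_E)>{\sf h}(x_E)$$
with a constant $c_K>0$. So for $y\in H(\Ad)$ above $E$, exactly one coset $\gamma\in P(K)\backslash H(K)$ satisfies ${\sf h}(\gamma y)<{\sf h}_E$. We call it the {\em leading coset} of $y$. It satisfies ${\sf h}(\gamma y)={\sf h}(x_E)$.

\begin{lm}\label{lmball}
Let $k\leqq A$, and let $y\colon F^k\to H(\Ad)$ be constant outside $w$ and polynomial of degree at most $A$ at $w$. Let ${\cal B}\subset F^k$ be a ball, and let $\Gamma$ be a set of cosets such that $\sup_{s\in\cal B}{\sf h}(\gamma y(s))\geqq{\sf h}_E$ for all $\gamma\in\Gamma$. Then the proportion of $s\in{\cal B}$ for which $y(s)$ lies above $E$ with leading coset in $\Gamma$ is $\ll q^{-\delta\dep(E)}$.
\end{lm}

\begin{proof}
A non-zero polynomial of degree at most $l$ on $F^k$ is at most $\varepsilon$ times its supremum on a ball only on a proportion $\ll\varepsilon^{1/kl}$ of that ball \cite{KT}.

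Let $s$ be a point to be counted, with leading coset $\gamma$. Let ${\cal B}_s\subsetneq{\cal B}$ be the largest ball around $s$ on which ${\sf h}(\gamma y(\cdot))<{\sf h}_E$. Every point to be counted in ${\cal B}_s$ has leading coset $\gamma$. So two such balls are equal or disjoint. Apply the inequality above to a suitable coordinate of $y(\cdot)^{-1}\gamma^{-1}e_\alpha$ on the next larger ball. It shows that ${\sf h}(\gamma y(\cdot))={\sf h}(x_E)$ only on a proportion $\ll q^{-\delta\dep(E)}$ of ${\cal B}_s$.
\end{proof}

\begin{pr}\label{prcusp}
{\rm 1.} For every $\sigma(H(F))$-invariant probability measure $\mu$ on $X$, we have $\mu(X\setminus X_R)\ll q^{-\delta R}$, uniformly in $\mu$.

{\rm 2.} Let $b\in H(\Ad)$. Consider the $x\in E$ for which there exists $\gamma\in H(K)$ with $\rho_\gamma$ surjective and $x^{-1}\gamma\sigma(x)\in\K(0)b$. Their proportion in $E$ is $\ll q^{-\delta\dep(E)}$, uniformly in $b$.
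\end{pr}

\begin{proof}
We may assume $\dep(E)$ large. Let ${\cal B}_\varrho$ be the ball of radius $\varrho\geqq1$ around $0$. For a polynomial of bounded degree, the supremum on ${\cal B}_\varrho$ is $\gg\varrho$ times the norm of each non-constant coefficient.

1. Put $g(s)=\prod_\beta u_\beta(s_\beta)$, the product over all roots, and $y(s)=y\,\sigma(g(s))$ for $y\in H(\Ad)$. No non-zero vector is fixed by all $\sigma(g(s))$. Hence $\sup_{{\cal B}_\varrho}{\sf h}(\gamma y(s))\gg\varrho\,{\sf h}(\gamma y)$. For fixed $y$, the numbers ${\sf h}(\gamma y)$ are bounded below. So Lemma \ref{lmball} applies to the set of all cosets once $\varrho$ is large in terms of $y$. Invariance of $\mu$ and Fatou's lemma give $\mu(E)\ll q^{-\delta\dep(E)}$. Now sum over $E$.

2. Every root $\beta$ of $U_P$ satisfies $|\beta(t)|_\Ad\gg q^{\dep(E)}$. Riemann--Roch, applied along a filtration of $U_P$ by root subgroups, gives $U_P(\Ad)x_E\subset U_P(K)x_E\K(0)$. Let $u(s)$ parametrize $U_P(F)$ by root subgroups. Then for each $s$, the point $x=u(s)x_Ek$ is uniformly distributed in $E$ as $k$ runs through $\K(0)$.

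Put $y(s)=\sigma(u(s))\sigma(x_Ek)b^{-1}$. If $x$ has the stated property, then $\gamma y(s)\in x\K(0)$. So $y(s)$ lies above $E$ with leading coset $\gamma$. Since $\rho_\gamma$ is surjective, $\gamma\notin P(K)$.

It remains to check the hypothesis of Lemma \ref{lmball} for all non-trivial cosets and for $\varrho$ large. Write $\sigma(u(s))^{-1}=\sum_Is^ID_I$, with operators $D_I$ defined over $\F_p$. The vector $e=\gamma^{-1}e_\alpha$ is not $U_P$-invariant, so $D_Ie\ne0$ for some $I\neq0$. Up to a constant independent of $\gamma,k$ and $\varrho$, the supremum of ${\sf h}(\gamma y(s))$ on ${\cal B}_\varrho$ is at least
$$\varrho\,\|D_Ie\|_w\prod_{v\ne w}\|e\|_v\geqq\varrho\,\|D_Ie\|\geqq\varrho.$$
So the lemma applies for each $k$, and we average over $k$.
\end{proof}

\subsection{The graph of Frobenius}

Let $D$ be a reduced effective divisor not containing $w$. Let $\pi_D$ be an id\`ele which is a uniformizer at each place of $D$ and is $1$ elsewhere. Let $\nu_D$ be the image of $\mu_X$ under
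$$X\to X\times X,\qquad x\mapsto(x,\sigma(x)\pi_D^\lambda).$$

\begin{thm}\label{thmeq}
For cells $c,c'$ of level $\n$, we have
$$|\nu_D(c\times c')-\mu_X(c)\mu_X(c')|\ll q^{A\deg\n-\delta\deg D}.$$
\end{thm}

We treat $\nu_D$ and its second marginal together. For $g\in H(F)$, put
$$
\begin{array}{lllll}
{\rm(I)}&Y=X,&\Psi(x)=\sigma(x)\pi_D^\lambda,&\Delta(g)=\sigma(g),&\iota(g)=g;\\
{\rm(II)}&Y=X^2,&\Psi(x)=(x,\sigma(x)\pi_D^\lambda),&\Delta(g)=(g,\sigma(g)),&\iota(g)=(1,g).
\end{array}
$$
In both cases $\Psi(xg)=\Psi(x)\Delta(g)$, so $\mu=\Psi_*\mu_X$ is invariant under $\Delta(H(F))$.

Let $\m$ be the part of $\n$ outside $w$. A {\em $j$-cell} of $Y$ is a cell of level $\m+jw$, or a product of two such cells. For a signed measure $\mu'$, let $\|\mu'\|_j$ be the supremum of $|\mu'(c)|$ over the $j$-cells. If $g$ lies in $H(F)$, resp.\ $H(F)^2$, with components of size at most $R$, then a translate of a $j$-cell by $g^{-1}$ is a union of at most $Q^{AR}$ of the $(j+MR)$-cells. Thus
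\begin{equation}
\|\mu'g\|_j\leqq Q^{AR}\|\mu'\|_{j+MR}.
\label{eqtr}
\end{equation}

Let $t=\theta^\vee(\pi)$, and let $\Pi_j$ be the operator of averaging over $\K_j$. By strong approximation \cite{Pr}, the space $L^2_0(X)$ of functions of mean zero has no $H(F)$-invariant vector. Since the rank is at least $2$, Oh's bound \cite[Theorem 1.1]{Oh} applies to it. For $\K_0$-finite unit vectors $\phi,\phi'$ and $i\geqq0$, it gives
$$|\langle t^i\phi,\phi'\rangle|\ll(\dim\langle\K_0\phi\rangle\dim\langle\K_0\phi'\rangle)^{1/2}Q^{-i/2}.$$
Hence
\begin{equation}
\|\Pi_jt^i\Pi_j\|_{L^2_0(X)}\ll Q^{M^2j-i/2}.
\label{eqgap}
\end{equation}
We will also use that ${\rm Lie}\,H$ is an absolutely irreducible representation of $G$, since $p>h$ \cite{St}.

\begin{lm}\label{lmdrift}
Let $j\geqq1$ and $\ell=\deg(\m+jw)$. There exists $z\in F$ with $0\leqq{\rm ord}(z)<2p$, and with $p\nmid{\rm ord}(z)$ in case {\rm(I)}, such that
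$$\|\mu\,\iota(u_\theta(z))-\mu\|_j\ll q^{A\ell-\delta\deg D}.$$
\end{lm}

\begin{proof}
The left side is at most $1$. So we may assume that $\deg D$ is large and that $\ell/\deg D$ is small in terms of $H$ and $p$. Put $e_0=\lfloor\deg D/(4M^2\deg w)\rfloor$ and $i_0=\lfloor e_0/2p\rfloor$. Then $e_0\geqq2pj$.

First we define good points. Let $\mu_{x,i}$ be the distribution of $\Psi(xkt^i)$ for $k$ uniform in $\K_j$. For a $j$-cell $c$, the function $\phi_c=1_c\circ\Psi$ is $\K_j$-invariant, and $\mu_{x,i}(c)=(\Pi_jt^i\phi_c)(x)$. Since $\sum_c\|\phi_c\|_2^2=1$, the bound (\ref{eqgap}) gives
$$\int_X\|\mu_{x,i}-\mu\|_j^2\,d\mu_X(x)\ll Q^{2M^2j-i}.$$
Call $x$ {\em good} if $\|\mu_{xg,i}-\mu\|_j\leqq\eta$ for all $g\in G\subset\K_0$ and all $i\geqq i_0$. By Chebyshev's inequality, the good points have measure at least $3/4$ for some $\eta\ll Q^{M^2j-i_0/2}$. They form a $\K_j$-stable set, and $\eta\ll q^{A\ell-\delta\deg D}$.

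Next we find two good points with nearby images. By Proposition \ref{prcusp}.1, there is $R=O(1)$ such that $X_R$, resp.\ $X_R^2$, has $\mu$-measure at least $3/4$. This set contains $\ll q^{2M^2\deg(\m+e_0w)}\leqq q^{\deg D}$ of the $e_0$-cells. So some set ${\cal G}$ of good points, of measure $\gg q^{-\deg D}$, is mapped by $\Psi$ into one $e_0$-cell. Fix $x\in{\cal G}$. For $x'\in{\cal G}$, write $\Psi(x')=\Psi(x)g$ with $g$ in $\K(\m+e_0w)$, resp.\ in its square.

Suppose that $g_w\in\Delta(H(F))$. Lift $x,x'$ to $H(\Ad)$, and let $g_2$ be the last component of $g$. Then
$$\sigma(x')\pi_D^\lambda=\gamma\,\sigma(x)\pi_D^\lambda g_2$$
for some $\gamma\in H(K)$. The component at $w$ shows that $\gamma$ has entries in $K\cap F^p=K^p$. So $\gamma=\sigma(\gamma_0)$ with $\gamma_0\in H(K)$. By Lemma \ref{lmorb}.3, the element $x^{-1}\gamma_0^{-1}x'$ lies in a fixed subgroup of $\K(0)$ which is an Iwahori subgroup at each place of $D$. Hence such $x'$ lie in a set of measure $\ll q^{-N\deg D}$. As $N\geqq3$, we can choose $x'\in{\cal G}$ with $g_w\notin\Delta(H(F))$.

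We now move $x'$ by an element of $\K_{\lceil e_0/p\rceil}\subset\K_j$, so that $g_w=\iota(g')$ with $g'\in\K_e\setminus\K_{e+1}$ and $e\geqq e_0$. In case (II), use the inverse of the first component of $g_w$. In case (I), make $e$ maximal, which is possible by compactness. Then $p\nmid e$, because $\sigma$ maps $\K_m/\K_{m+1}$ onto $\K_{pm}/\K_{pm+1}$. By the irreducibility of ${\rm Lie}\,H$, after multiplying $x$ and $x'$ by the same element of $G$, the $U_\theta$-coordinate of $g'$ in the big cell has valuation exactly $e$.

Take $i=\lfloor e/2p\rfloor\geqq i_0$. Conjugation by $\sigma(t)^{-i}$ multiplies the $U_\beta$-coordinate by $\pi^{-pi\langle\theta^\vee,\beta\rangle}$. Here $\langle\theta^\vee,\beta\rangle$ is $2$ for $\beta=\theta$ and at most $1$ otherwise. For $k\in\K_j$ we have $\sigma(k)^{-1}g'\sigma(k)\in g'\K_{e+j}$. Hence
$$\sigma(kt^i)^{-1}g'\sigma(kt^i)\in u_\theta(z)\K_j,$$
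with $z$ independent of $k$ and ${\rm ord}(z)=e-2pi$. Thus $\mu_{x',i}$ and $\mu_{x,i}\,\iota(u_\theta(z))$ agree on $j$-cells. The element $\iota(u_\theta(z))$ permutes the $j$-cells, so $\|\mu\,\iota(u_\theta(z))-\mu\|_j\leqq2\eta$.
\end{proof}

\begin{lm}\label{lmgen}
Let $\K_1$ act on $X$ in case {\rm(I)}, and on the first factor of $X^2$ in case {\rm(II)}. For $j\geqq1$ and $k\in\K_1$, we have $\|\mu k-\mu\|_j\ll q^{A\deg(\m+jw)-\delta\deg D}$.
\end{lm}

\begin{proof}
In case (II) we have $(k,1)=\Delta(k)\iota(\sigma(k))^{-1}$. So it suffices to treat $\iota(g)$ for $g\in\K_1$ in case (I), and for $g\in\sigma(\K_1)$ in case (II). We show that such a $g$ is a product of boundedly many elements $\sigma(l)u_\theta(z)^{\pm1}\sigma(l)^{-1}$, with $l$ in a compact subset of $H(F)$, uniformly for $z$ as in Lemma \ref{lmdrift}. The assertion then follows from that lemma at level $j+O(1)$, from (\ref{eqtr}), and from the $\Delta(H(F))$-invariance of $\mu$.

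Taking $l=\theta^\vee(y)$ gives $u_\theta(y^{2p}z)$. We have $y=y_+^2-y_-^2$ for $y_\pm=(yy_0^{-1}\pm y_0)/2$. If $y$ stays in a compact set and $y_0$ is large and fixed, then $y_\pm$ stay in a compact subset of $F^\times$. So we obtain $u_\theta(y^pz)$ for $y$ in any fixed compact set.

The long root subgroups are conjugate under $G$, and $\theta=\alpha+\beta$ for long roots with $[u_\alpha(y),u_\beta(y')]=u_\theta(\pm yy')$. So commutators give $u_\theta(y^pz^m)$ for $1\leqq m\leqq p$. Taking $m=p$, we obtain $u_\theta(y^p)$ for all $y\in{\cal O}$. In case (I), the elements $z,\ldots,z^p$ have distinct valuations modulo $p$ and form a basis of $F$ over $F^p$. So there we obtain $u_\theta(y)$ for all $y\in{\cal O}$.

Finally choose $g_i\in G$ such that ${\rm Lie}\,H$ is the direct sum of the lines $g_i({\rm Lie}\,U_\theta)g_i^{-1}$. The map $(y_i)\mapsto\prod_ig_iu_\theta(y_i)g_i^{-1}$ is \'etale at $0$ and commutes with $\sigma$. It maps $(\pi{\cal O})^{\dim H}$ onto $\K_1$, and the tuples of $p$-th powers in it onto $\sigma(\K_1)$.
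\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmeq}}]
For $i\geqq0$, put $\phi=\Pi_1t^{pi}\Pi_1t^{-pi}1_c$. Conjugate the estimate of Lemma \ref{lmgen} by $\Delta(t^i)$ in case (I), and by $\Delta(t^{pi})$ in case (II). By (\ref{eqtr}), replacing $1_c$ by $\phi$ changes $\int1_c\,d\mu$, resp.\ $\int1_c\otimes1_{c'}\,d\mu$, by
$$\ll q^{A(\deg\n+i\deg w)-\delta\deg D}.$$

By (\ref{eqgap}) we have $\|\phi-\mu_X(c)\|_2\ll Q^{-i}$. The function $\phi$ is constant on cells of level $\m+w$. So (\ref{eqcell}) gives $|\phi-\mu_X(c)|\ll q^{A(R+\deg\n)}Q^{-i}$ on $X_R$. Elsewhere this difference is at most $1$, and Proposition \ref{prcusp}.1 bounds the measure of the complement.

Take $i=\lfloor\delta_1\deg D/\deg w\rfloor$ and $R=1+\delta_2\deg D$, with $\delta_1$ small and then $\delta_2$ small. Up to errors of the required size, case (I) shows that the second marginal of $\nu_D$ agrees with $\mu_X$ on cells. Case (II) shows that $\nu_D(c\times c')$ is $\mu_X(c)$ times the value of this marginal on $c'$.
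\end{proof}

\section{Counting extensions}

\subsection{Prescribed local classes}

We give $H(\Ad)$ the Haar measure $dx$ with $\vol\K(0)=1$, and we write $q_v=q^{\deg v}$.

\begin{pr}\label{prtrace}
Let $D$ be as in Theorem {\rm\ref{thmeq}}, let $\n$ be an effective divisor and let $b\in H(\Ad)$. Put $\ell=\deg\n+\sum_v|b_v|\deg v$, and let $\varphi=\prod_v\varphi_v$ be the characteristic function of $\K(\n)b\pi_D^{-\lambda}$. Then
$$\frac1{|G|}\sum_{\rho\ {\rm surjective}}\ \prod_vO_{\varphi_v}(\rho_v)=\vol\K(\n)+O(q^{A\ell-\delta\deg D}).$$
\end{pr}

\begin{proof}
By unfolding, the left side equals
$$\int_X\sum_{\gamma}\varphi(x^{-1}\gamma\sigma(x))\,dx,$$
where $\gamma$ runs through the elements of $H(K)$ with $\rho_\gamma$ surjective. On a cell $E$ of level $0$, the integrand is at most the order of the stabilizer, which is $1/\vol(E)$. By Proposition \ref{prcusp}.2, the complement of $X_R$ contributes $\ll q^{-\delta R}$. In particular the whole integral is $O(1)$. So we may assume that $\deg D$ is large and $\ell\leqq\deg D$.

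Let $I_R(\varphi)$ be the integral over $X_R$ of the sum over {\em all} $\gamma\in H(K)$. For $x$ in a cell $c$ of level $\n$, this sum is $\vol\K(\n)/\vol(c)$ if $\sigma(x)\pi_D^\lambda\in cb$, and $0$ otherwise. Both $c$ and $cb$ are unions of at most $q^{A\ell}$ cells of a level of degree at most $A\ell$. So Theorem \ref{thmeq} and (\ref{eqcell}) give
\begin{equation}
I_R(\varphi)=\vol\K(\n)\sum_{c\subset X_R}\frac{\nu_D(c\times cb)}{\mu_X(c)}
=\mu_X(X_R)\int\varphi+O(q^{A(\ell+R)-\delta\deg D}).
\label{eqIR}
\end{equation}

It remains to bound the contribution to $I_R(\varphi)$ of the $\gamma$ with $\rho_\gamma$ not surjective. The image of such a $\rho_\gamma$ misses some conjugacy class ${\cal C}$ of $G$. Let ${\cal P}$ be the set of places $v$ of degree $j$ which lie outside $\n+D$ and satisfy $|b_v|=0$. For $v\in{\cal P}$ and $k\in H({\cal O}_v)$, put
$$\chi_v(k)=1_{\cal C}(\rho_k({\rm Frob}_v))-|{\cal C}|/|G|.$$
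This depends only on $k$ modulo $v$ by Lemma \ref{lmsize}.1, and has mean zero by Lemma \ref{lmorb}. The $\gamma$ missing ${\cal C}$ contribute at most
$$|G|^2\,I_R\Bigl(\varphi\cdot\Bigl(\frac1{\#{\cal P}}\sum_{v\in\cal P}\chi_v\Bigr)^2\Bigr)\ll\frac1{\#{\cal P}}+q^{A(\ell+R+j)-\delta\deg D}.$$
Here we expanded the square and applied (\ref{eqIR}) to the cosets of $\K(\n+v+v')$.

Take $R$ and $j$ to be about $\delta_1\deg D$ with $\delta_1$ small. Then $\#{\cal P}\gg q^{j/2}$, and $1-\mu_X(X_R)\ll q^{-\delta R}$ by Proposition \ref{prcusp}.1. The assertion follows.
\end{proof}

Let $\xi=(\xi_v)_{v\in S}$ be a family of local classes indexed by a finite set of places. Let $D$ be any reduced effective divisor disjoint from $S$. Put
$$\mass(\xi)=\prod_{v\in S}\mass(\xi_v),\qquad m_D=\prod_{v\in D}\#(H/B)(\F_{q_v}),$$
$$I(D,\xi)=\frac1{|G|}\sum_\rho\prod_{v\in D}O_\lambda(\rho_v).$$
The last sum is over the surjections $\rho$ unramified outside $S\cup D$ with $\rho_v\in\xi_v$ for $v\in S$.

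\begin{cor}\label{corloc}
Put $\ell=\sum_{v\in S}(1+f(\xi_v))\deg v$. Then
$$I(D,\xi)=m_D\bigl(\mass(\xi)+O(q^{A\ell-\delta\deg D})\bigr).$$
\end{cor}

\begin{proof}
For $v\in S$, Lemma \ref{lmsize} gives $b_v$ and $j_v$, with $|b_v|$ and $j_v$ at most $A(1+f(\xi_v))$, such that the coset $\K_{j_v}b_v\subset H(K_v)$ lies in $\xi_v$. By Lemma \ref{lmorb}.1, its orbital integral is $\vol(\K_{j_v})\mass(\xi_v)^{-1}1_{\xi_v}$. Apply Proposition \ref{prtrace} with $\n=\sum j_vv$, and use Lemma \ref{lmorb}.2 and 3 at the other places. If $w\in D$, remove it from $D$ and put $b_w=\pi^{-\lambda}$.
\end{proof}

When $\ell$ is large, we use a cruder bound.

\begin{lm}\label{lmmult}
With the same notation, $I(D,\xi)\ll C^{\ell+\deg D}\,m_D\mass(\xi)$.
\end{lm}

\begin{proof}
Fix also a class in the support of $O_\lambda$ at each $v\in D$. Suppose that some surjection $\rho_0$, unramified outside $S\cup D$, realizes all these classes, and let $Y_0$ be the covering curve. It is geometrically connected, since $G$ is non-abelian simple. By Lemma \ref{lmsize}.3 and the Hurwitz formula, its genus $g_0$ is at most $A(\ell+\deg D)+O(1)$.

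Any other such $\rho$ becomes unramified on $Y_0$. So it factors through an extension of $G$ by $\pi_1(Y_0)$. This extension is topologically generated by $2g_0+1+|G|$ elements \cite[Expos\'e X]{SGA1}. Hence there are $\ll C^{\ell+\deg D}$ such $\rho$. Now sum over the classes at $D$ with the weights $O_\lambda$, and use that every class has mass at least $1/|G|$.
\end{proof}

\subsection{The asymptotic formula}

\begin{thm}\label{thmmain}
Let $H$ be a split, simply connected, almost simple group of rank at least $2$ over $\F_p$, with $p$ sufficiently large in terms of its root system. Assume that $G=H(\F_p)$ has trivial center. Let $V$ be a complex representation on which $G$ acts non-trivially, and define $f_0$ and $a$ by {\rm(\ref{eqa})}.

There exist $q_0$ and $\delta>0$ such that, for every global function field $K$ of characteristic $p$ whose constant field has $q\geqq q_0$ elements,
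$${\cal N}(n)=|G|\,Z_n+O(q^{(a-\delta)n})=c(n)\,q^{an}+O(q^{(a-\delta)n}).$$
The number $c(n)\geqq0$ depends on $n$ only modulo $f_0$, and $c(0)>0$.
\end{thm}

\begin{proof}
We multiply the identities (\ref{eqdec}) over all places. A term of the product is given by a family $e=(e_v)_{v\in S}$ of error terms and a reduced divisor $D$ disjoint from $S$. Put $\xi_e=(\xi_{e_v})$, $c_e=\prod c_{e_v}$ and $\ell(e)=\sum f_{e_v}\deg v$. Then
$$\frac{{\cal N}(n)}{|G|}=\sum c_e\,I(D,\xi_e),\qquad Z_n=\sum c_e\,m_D\mass(\xi_e),$$
where both sums are over the pairs with $f_0\deg D+\ell(e)=n$. The number $\ell$ attached to $\xi_e$ in Corollary \ref{corloc} is at most $A\ell(e)$.

We have $\#(H/B)(\F_{q_v})=q_v^N+O(q_v^{N-1})$. Comparison with the zeta function of $K$ gives the first of the following bounds, and Proposition \ref{prerr} gives the second:
\begin{equation}
\sum_{\deg D=k}m_D\ll q^{(N+1)k}=q^{af_0k},\qquad
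\sum_{\ell(e)=k}|c_e|\mass(\xi_e)\ll q^{a'k}.
\label{eqsums}
\end{equation}
Since $\mass(\xi_e)\geqq|G|^{-\ell(e)}$, we also have $\sum_{\ell(e)=k}|c_e|\ll q^{Ak}$.

Let $0<\varepsilon<1$. By Corollary \ref{corloc}, the terms with $\ell(e)\leqq\varepsilon n$ contribute to ${\cal N}(n)/|G|-Z_n$ an amount
$$\ll q^{an+A\varepsilon n-\delta(1-\varepsilon)n/f_0}.$$
We fix $\varepsilon$, depending only on $H,p$ and $V$, so that this saves a power of $q^n$. By Lemma \ref{lmmult} and (\ref{eqsums}), the terms with $\ell(e)>\varepsilon n$ contribute to either sum an amount
$$\ll C^nq^{an-(a-a')\varepsilon n}.$$
The constant $C$ does not depend on $K$. So this also saves a power as soon as $q^{(a-a')\varepsilon}\geqq C^2$. This proves the first equality.

By (\ref{eqdec}) and Proposition \ref{prerr}, the Euler product
$$Z^*(s)=Z(s)/\zeta_K(f_0s-N)$$
converges absolutely for ${\rm Re}\,s>a-\delta$. As a function of $q^{-s}$, the zeta factor has $f_0$ simple poles on ${\rm Re}\,s=a$, and no other poles nearby. Cauchy's formula gives the second equality, with $c(n)$ periodic modulo $f_0$.

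The number $c(0)$ is a positive multiple of the average of $Z^*$ over these poles. There the factor of $Z^*$ at $v$ is $1-q_v^{-1}$ times the factor of $Z$, which has non-negative coefficients. Averaging retains the powers $q^{-ks}$ with $f_0\mid k$. So the average is at least
$$\prod_v(1-q_v^{-1})\bigl(1+\mass({\cal S}_v)\,q_v^{-N-1}\bigr),$$
where ${\cal S}_v$ is the set of generic classes of $K_v$. This product is positive by Proposition \ref{prgen}.2.
\end{proof}

\begin{cor}\label{cormain}
Let $G$ be as in Theorem {\rm\ref{thmmain}}, let $G_1$ be a proper subgroup, and take $V={\mathbf C}[G/G_1]$. Assume $q\geqq q_0$. Consider the separable extensions of $K$ of degree $[G:G_1]$ whose Galois group is isomorphic, as a permutation group, to $G$ acting on $G/G_1$.

Up to isomorphism, the number of those with discriminant of degree $n$ is
$$\frac{c(n)}{e}\,q^{an}+O(q^{(a-\delta)n}),$$
where $e$ is the number of automorphisms of $G$ preserving the conjugacy class of $G_1$. In particular, the number of those with discriminant of norm at most $x$ has order of magnitude $x^a$.
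\end{cor}

\begin{proof}
Send $\rho$ to the fixed field of $\rho^{-1}(G_1)$. Since $G$ is simple, each isomorphism class of fields arises from exactly $e$ surjections. Its discriminant is the Artin conductor of $V\circ\rho$.
\end{proof}

\begin{ex}\label{exSL}
{\rm
Let $p\equiv2\bmod3$ be large, and let $G=SL_3(\F_p)$ act on the $p^2+p+1$ points of the projective plane. The groups $U(\F_p)$ and $U(\F_p)\lambda(\F_p^\times)$ have $3$ orbits, and $U_2(\F_p)$ has $2p+1$ orbits. Hence
$$f_0=(p^2+p-2)+\frac{(p^2+p-2)+(p^2-p)}{p-1}=p^2+3p.$$
For $q$ large, the number of extensions of degree $p^2+p+1$ with this Galois group and with discriminant of norm at most $x$ has order of magnitude $x^{4/(p^2+3p)}$. The least index of a non-trivial element of $G$ is $(p^2-1)/2$, attained by the involutions. So Malle's formula, which only sees tame ramification, would give $x^{2/(p^2-1)}$.
}
\end{ex}

\end{document}
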